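\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cont}{\mathcal{H}_\infty}
\newcommand{\eps}{\varepsilon}

\title{Sharp regularity criteria for triangulation of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how regular the coordinate changes of a manifold must be in order to guarantee a triangulation. We consider atlases on a closed topological $m$-manifold whose transition maps are locally bi-Lipschitz and have second derivatives in $L^p$. When $m\ge5$, every manifold has such an atlas for $p<3$, whereas an atlas with $p=3$ exists if and only if the manifold is piecewise linear. For every $p$ we identify exactly which manifolds occur. When $m=4$, an atlas with $p=3$ forces a differentiable structure. The triangulation comes from a criterion in local charts that involves no derivatives. It follows that Lipschitz submanifolds of Euclidean space with curvature in $L^3$ are triangulable, and that no smaller exponent will do.
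\end{abstract}

\tableofcontents

\section{Introduction}

To \emph{triangulate} a manifold $M$ is to find a simplicial complex whose underlying space is homeomorphic to $M$. The manifold is \emph{piecewise linear} (PL) if the complex can be chosen so that the link of each vertex is a PL sphere. Every $C^1$ manifold is PL. On the other hand, in each dimension $m\ge5$ there are closed manifolds that cannot be triangulated at all, and they still have atlases with bi-Lipschitz transition maps. Somewhere between Lipschitz and $C^1$, then, the charts begin to force a triangulation.

This paper locates that point. The motivation comes from the work of Boissonnat, Dyer, Ghosh and Wintraecken \cite{BDGW}, who gave triangulation criteria that are checked in coordinate charts and make no mention of differentiability. All of their examples were differentiable, and they asked whether this is forced by the criteria. That particular question has a short negative answer (Proposition~\ref{prop:bdgw}). Behind it lies a more basic one: how much differentiability does a triangulation need?

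Call an atlas a \emph{$W^{2,p}$ atlas} if its transition maps are locally bi-Lipschitz and have locally $p$-integrable second derivatives. We show that a closed manifold of dimension $m\ge5$ has a $W^{2,p}$ atlas exactly when the obstructions to smoothing it vanish on complexes of dimension $\lfloor p\rfloor+1$ (Theorem~\ref{thm:class}). In particular:
\begin{center}
\begin{tabular}{l|l}
exponent & manifolds that have a $W^{2,p}$ atlas\\ \hline
$1\le p<3$ & all topological manifolds\\
$3\le p<7$ & exactly the PL manifolds\\
$p\ge m-1$ & exactly the smoothable manifolds
\end{tabular}
\end{center}
Thus the threshold for triangulability is $p=3$, whatever the dimension, and PL manifolds are characterized by an analytic condition. The threshold is as sharp as it can be. Every manifold has an atlas for which the set where the second derivatives exceed $\lambda$ has volume $O(\lambda^{-3})$, while volume $o(\lambda^{-3})$ forces a PL triangulation.

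The last line of the table also holds for $m=4$, so a Lipschitz $4$-manifold with second derivatives in $L^3$ is smoothable. We do not settle the case $m=4$, $p<3$. Also, our conclusions concern the underlying topological manifold: the triangulations we produce are not claimed to be Lipschitz in the given charts.

\subsection*{Relation to other work}

The triangulation of $C^1$ manifolds is due to Cairns \cite{Cairns} and Whitehead \cite{Wh40}, and Whitney \cite{Whitney} later obtained it by intersecting the manifold with a grid. In every dimension $m\ge5$, Kirby and Siebenmann \cite{KS} found manifolds that are not PL, and Manolescu \cite{Man} showed that some are not homeomorphic to any simplicial complex. Sullivan \cite{Su79} proved that all manifolds of dimension $m\ne4$ have Lipschitz atlases; in dimension four this fails \cite{DS}. The first line of the table adds a derivative to Sullivan's theorem, which we use as the starting point of our construction.

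Several conditions weaker than $C^1$ are known to give a smooth structure. Whitehead \cite{Wh61} used a continuous field of transverse planes. Sullivan \cite{Su95} introduced cotangent structures on Lipschitz manifolds. Heinonen and Keith \cite{HK} showed that a cotangent structure with $W^{1,2}$ frames implies smoothability, and Gao \cite{Gao} recently obtained the same conclusion from a condition on the Dirac operator, as Sullivan had conjectured. Each of these hypotheses provides a vector bundle at the outset. They therefore detect smooth structures, and say nothing about manifolds that are only PL.

Sobolev conditions on charts and immersions have been studied at or above the critical exponent $p=m$, where the first derivative has vanishing mean oscillation at every point; see \cite{ACR} and \cite{MR} for recent results. The closest work that we know below the critical exponent is that of Gong \cite{Gong}. He proved a Schoenflies theorem for bi-Lipschitz $W^{2,p}$ maps with $p<m$, and used exotic spheres to show that it fails for $p>m=7$. We know of no earlier triangulation theorem for atlases with subcritical exponent, and no earlier construction of $W^{2,p}$ atlases on manifolds that are not PL.

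Our arguments borrow several ideas. That a Sobolev map sees the topology of a generic $\lfloor p\rfloor$-skeleton is a basic principle in the work of Bethuel \cite{Be} and Hang and Lin \cite{HL}. Smoothing nearly linear maps by averaging goes back at least to Shikata \cite{Sh}, and gluing nearby charts with the deformation theorem of Edwards and Kirby \cite{EK} goes back to Cheeger and Kister \cite{CK}. Removing a skeleton in order to avoid smoothing obstructions is classical \cite{Mu}; see \cite{Seven} for a recent use. Treating Whitney cubes one colour at a time, with finitely many local models, is the method of Tukia and V\"ais\"al\"a \cite{TV82}.

\subsection*{Outline}

Section~\ref{sec:criteria} establishes the triangulation criteria, which are summarized in Theorem~\ref{thm:criteria}. They ask that the transition maps be nearly affine, at some small scale, outside a set that a generic $3$-complex will miss.

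Section~\ref{sec:construct} shows that the criteria are optimal, by constructing atlases that are smooth outside a set of the appropriate codimension (Theorem~\ref{thm:construct}). Classical smoothing theory provides the smoothness but gives no estimate. The main work is to obtain scale-invariant bounds on the derivatives, and these come from the finiteness of the homotopy groups of $\mathrm{Top}/\mathrm{O}$.

In Section~\ref{sec:apps} the two theorems are combined, and applied to submanifolds of Euclidean space and to the question of \cite{BDGW}. The results that we quote from smoothing theory are stated in Appendix~\ref{app:smoothing}. Appendix~\ref{app:extend} derives two extension lemmas from \cite{EK}.

\section{The triangulation criteria}
\label{sec:criteria}

Throughout, $M$ is a closed connected topological manifold of dimension $m\ge4$. (In lower dimensions all manifolds are smoothable.) An atlas is \emph{Lipschitz} if its transition maps are locally bi-Lipschitz.

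\begin{notation}[balls and neighbourhoods]
The open ball in $\R^m$ with centre $x$ and radius $t$ is $B(x,t)$, and $B(t)=B(0,t)$. Open balls in $M$ are written $B_M(x,t)$. The open $\rho$-neighbourhood of a set $A$ is $A^\rho$. The \emph{Hausdorff content} $\cont^a(S)$ is the infimum of $\sum\rho_l^a$ over countable covers of $S$ by open balls of radii $\rho_l$.
\end{notation}

\begin{notation}[normalized atlas]
\label{not:atlas}
Given a Lipschitz atlas, we may restrict finitely many of its charts and compose them with similarities to obtain homeomorphisms
\[
\phi_i\colon U_i(5)\to B(5),\qquad 1\le i\le n,
\]
such that the sets $U_i(1)$ cover $M$. Here $U_i(t)=\phi_i^{-1}(B(t))$, and we abbreviate $U_i(4)$ to $U_i$. Fix a smooth function $\chi_0\colon\R^m\to[0,1]$ that is supported in $B(5)$ and equals $1$ on $B(4)$. The map
\begin{equation}\label{eq:embed}
\bigl(\chi_0\circ\phi_i,\ (\chi_0\circ\phi_i)\,\phi_i\bigr)_{1\le i\le n}\colon M\to\R^N
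\end{equation}
is an embedding. We identify $M$ with its image, and write $d$ for the Euclidean distance. Each $\phi_i|_{U_i}$ is the restriction of a coordinate projection, and it has a Lipschitz inverse. We fix $L\ge1$ so that all these maps are $L$-bi-Lipschitz. Constants $c,C>0$ may depend on the atlas.
\end{notation}

The next definition measures how far the transition maps are from being affine.

\begin{de}[flatness]
For $x\in M$ and small $r>0$, let
\[
\beta(x,r)=\max_{i,j}\ \inf_{A}\ \sup_{y\in B_M(x,r)}\frac{|\phi_i(y)-A(\phi_j(y))|}{r},
\]
where $i,j$ range over the indices with $x\in U_i(3)\cap U_j(3)$, and $A$ ranges over affine maps. Put $S(\eta,r)=\{x:\beta(x,r)>\eta\}$. For an integer $k\le m-1$, the atlas is \emph{flat in codimension $k$} if
\[
\liminf_{r\to0}\ \cont^{m-k}\bigl(S(\eta,r)\bigr)=0\qquad\text{for every }\eta>0.
\]
\end{de}

For example, this holds if the transition maps are $C^1$ outside a closed set of zero $(m-k)$-dimensional measure, since $S(\eta,r)$ then lies in any given neighbourhood of that set once $r$ is small. Our main example is the following.

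\begin{lem}[Sobolev atlases are flat]
\label{lem:sobolev}
Let $2\le k\le m-1$. Suppose that each transition map $f$ of a normalized Lipschitz atlas lies in $W^{2,1}_{\mathrm{loc}}$, and that on compact subsets of its domain
\begin{equation}\label{eq:littleo}
\vol\{|D^2f|>\lambda\}=o(\lambda^{-k})\qquad\text{as }\lambda\to\infty.
\end{equation}
Then the atlas is flat in codimension $k$. In particular, this is true of $W^{2,k}$ atlases.
\end{lem}

\begin{proof}
Fix $\eta\in(0,1)$, allow the constants to depend on it, and fix $f=\phi_i\circ\phi_j^{-1}$. Consider a point $x$ that belongs to $S(\eta,r)$ on account of the pair $(i,j)$. For small $r$ the ball $B_x=B(\phi_j(x),Lr)$ lies in $\phi_j(U_i\cap U_j)$. Let $A$ be the affine map for which $f-A$ and $D(f-A)$ have mean zero on $B_x$. The map $f-A$ is $2L^2$-Lipschitz on $B_x$, and its norm exceeds $\eta r$ somewhere, so its mean norm is at least $cr$. Two applications of the Poincar\'e inequality show that the mean of $|D^2f|$ on $B_x$ is at least $2c'/r$ for some $c'>0$. Hence
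\[
\int_{B_x\cap E}|D^2f|\ge c\,r^{m-1},\qquad\text{where }E=\{y\in\phi_j(U_i\cap U_j):|D^2f(y)|>c'/r\}.
\]
Since $k>1$, integrating \eqref{eq:littleo} gives $\int_E|D^2f|=o(r^{k-1})$. A maximal family of disjoint balls $B_x$ therefore has $o(r^{k-m})$ members. The balls in $M$ of radius $2L^2r$ about the corresponding points cover all the points under consideration, so these points form a set of content $o(1)$. Summing over $(i,j)$ proves flatness. Finally, \eqref{eq:littleo} holds whenever $D^2f\in L^k_{\mathrm{loc}}$.
\end{proof}

\subsection{Smoothing near a flat set}

Our first task is to modify the charts so that they become smoothly related near a set on which $\beta$ is small. The modified charts are only topological elsewhere, but they keep their domains. This will allow us to use them to fill in the rest of the manifold.

\begin{lem}[smoothing near a flat set]
\label{lem:near}
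Let $\Gamma_\nu\subset M$ be compact sets, and suppose that $r_\nu\to0$ and $\sup_{\Gamma_\nu}\beta(\cdot,r_\nu)\to0$. Then for large $\nu$ there are topological embeddings $\psi_i\colon U_i\to\R^m$, and an open set $W\supset\Gamma_\nu$, such that the restrictions of the $\psi_i$ to the sets $W\cap U_i(2)$ form a smooth atlas for $W$.
\end{lem}

\begin{proof}
We suppress the index $\nu$. All statements are meant for large $\nu$, and the symbol $o(\cdot)$ is uniform in the points involved. Choose $\eta>0$, tending to zero, with $\beta(\cdot,r)<\eta$ on $\Gamma$. Put $s=\sqrt\eta\,r$, so that $s=o(r)$ and $\eta r=o(s)$. Define the constants
\[
\rho_i=1+(n-i)(4L^2+2),\qquad R=2\rho_0,
\]
and let $G_i(\rho)$ be the open $\rho s$-neighbourhood in $M$ of $\Gamma\cap\overline{U_i(2)}$.

Suppose $x\in G_j(R)\cap G_l(R)$. The ball $B_M(x,Rs)$ lies within distance $r$ of a point of $\Gamma\cap U_j(3)\cap U_l(3)$. So there is a linear map $A_{jl}(x)$ such that
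\begin{equation}\label{eq:lin}
\phi_j(y)-\phi_j(x)=A_{jl}(x)\bigl(\phi_l(y)-\phi_l(x)\bigr)+o(s)\qquad\text{for }y\in B_M(x,Rs).
\end{equation}
This relation, even on a ball of half the radius, determines $A_{jl}(x)$ up to $o(1)$. Consequently, wherever the terms are defined,
\begin{equation}\label{eq:cocycle}
\begin{gathered}
\|A_{jl}(x)^{\pm1}\|\le 2L^2,\qquad A_{ij}(x)A_{jl}(x)=A_{il}(x)+o(1),\\
A_{jl}(x')=A_{jl}(x)+o(1)\quad\text{if }d(x,x')\le Rs/2.
\end{gathered}
\end{equation}

We construct homeomorphisms $H_1,\dots,H_n$ of $\R^m$ with $|H_j-\id|=o(s)$, and set $\psi_j=H_j\circ\phi_j$. After $i$ steps we require the following.
\begin{itemize}
\item[$(*_i)$] For $j,l\le i$ and $x\in G_j(\rho_i)\cap G_l(\rho_i)$, the map $\psi_j\circ\psi_l^{-1}$ is smooth near $\psi_l(x)$, and its differential there is $A_{jl}(x)+o(1)$.
\end{itemize}
We start with $H_1=\id$. Assume $(*_{i-1})$, so that the charts already constructed make $X=\bigcup_{j<i}G_j(\rho_{i-1})$ a smooth manifold. For $0\le t\le1$ put
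\[
P_t=G_i(\rho_i+t)\cap\bigcup_{j<i}G_j(\rho_i+t).
\]
Choose a maximal $s$-separated set $\{x_a\}$ in $P_1$, and indices $j(a)<i$ with $x_a\in G_{j(a)}(\rho_i+1)$. Let $\chi\ge0$ be a smooth function that equals $1$ on $B(2L)$ and is supported in $B(3L)$. Define
\begin{align*}
\chi_a&=\chi\bigl((\psi_{j(a)}-\phi_{j(a)}(x_a))/s\bigr),\\
u_a&=\phi_i(x_a)+A_{i\,j(a)}(x_a)\bigl(\psi_{j(a)}-\phi_{j(a)}(x_a)\bigr).
\end{align*}
The function $\chi_a$ equals $1$ on $B_M(x_a,s)$. It is supported in $B_M(x_a,4L^2s)\subset G_{j(a)}(\rho_{i-1})$, so it is smooth on $X$. These supports have bounded overlap, by a volume comparison in a chart. Thus the functions $w_a=\chi_a/\sum_b\chi_b$ form a smooth partition of unity on $P_1$, with differentials of size $O(1/s)$ in the charts $\psi_l$. Let $u=\sum_a w_au_a$.

By \eqref{eq:lin}, we have $u_a=\phi_i+o(s)$ on the support of $\chi_a$, and so $u=\phi_i+o(s)$. Let $x\in P_1\cap G_l(\rho_{i-1})$ with $l<i$, and take differentials in the chart $\psi_l$. By $(*_{i-1})$ and \eqref{eq:cocycle}, each relevant $u_a$ has differential $A_{il}(x)+o(1)$. Since $\sum_a Dw_a=0$,
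\begin{equation}\label{eq:du}
Du=\sum_a w_a\,Du_a+\sum_a\bigl(u_a(x)-\phi_i(x)\bigr)Dw_a=A_{il}(x)+o(1).
\end{equation}

The map $u$ is injective on $P_{1/2}$. Indeed, if $u(x)=u(x')$, then $d(x,x')=o(s)$. Choose $l<i$ with $x\in G_l(\rho_i+\frac12)$. The segment from $\psi_l(x)$ to $\psi_l(x')$ lies in $\psi_l(P_1\cap G_l(\rho_{i-1}))$, and along it $Du$ differs by $o(1)$ from the fixed invertible map $A_{il}(x)$. Hence $x=x'$.

So $u\circ\phi_i^{-1}$ is an embedding of the $s/(2L)$-neighbourhood of $\phi_i(P_0)$, and it is within $o(s)$ of the identity. Lemma~\ref{lem:uniform} provides a homeomorphism $H_i$, with $|H_i-\id|=o(s)$, that agrees with it on $\phi_i(P_0)$. Then $\psi_i=u$ on $P_0$, and $(*_i)$ follows from \eqref{eq:du} and the inverse function theorem.

Finally, let $W$ be the complement of $\bigcup_i\bigl(\overline{U_i(2)}\setminus G_i(1)\bigr)$. This set is open, it contains $\Gamma$, and $W\cap U_i(2)\subset G_i(1)$ for each $i$. The lemma follows from $(*_n)$.
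\end{proof}

\subsection{General position}

To use Lemma~\ref{lem:near}, we need to move a given complex off the set $S(\eta,r)$. A random perturbation will do this.

\begin{lem}[general position]
\label{lem:general}
Let $K$ be a finite complex of dimension at most $k\le m-1$, let $g\colon K\to M$ be Lipschitz, and let $\theta>0$. There is a $c>0$ with the following property. If $\cont^{m-k}(S)<c$, then $T(g(K))\cap S=\emptyset$ for some homeomorphism $T$ of $M$ that is isotopic to the identity and moves points by less than $\theta$.
\end{lem}

\begin{proof}
Let $\chi$ be a smooth function that equals $1$ on $B(2)$ and is supported in $B(3)$. For $a\in\R^m$, let $T_i^a$ be given in the chart $\phi_i$ by $y\mapsto y+\chi(y)a$, and by the identity outside $U_i$. For $|a|\le a_0$, with $a_0$ small, these are uniformly bi-Lipschitz homeomorphisms, and they are isotopic to the identity. Take $T=T_n^{a_n}\circ\dots\circ T_1^{a_1}$, where $a_1,\dots,a_n$ are independent and uniform in $B(a_0)$. We choose $a_0$ so small that each partial composition moves points by less than $\theta$ and maps each $U_i(1)$ into $U_i(2)$.

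Suppose $x\in U_i(1)$, and condition on the $a_j$ with $j\ne i$. The first $i-1$ maps take $x$ to a point of $U_i(2)$, on which $T_i^{a_i}$ acts by translation. The remaining maps are uniformly bi-Lipschitz. Hence $T(x)$ lies in a given ball of radius $\rho$ with probability at most $C\rho^m$.

For $\rho\le1$, the set $g(K)$ is covered by $C\rho^{-k}$ balls of radius $\rho$. So $T(g(K))$ meets a given ball of radius $\rho$ with probability at most $C\rho^{m-k}$, and this bound is trivial for $\rho\ge1$. Summing over a cover of $S$ by balls shows that $T(g(K))$ misses $S$ with positive probability, provided $\cont^{m-k}(S)<1/C$.
\end{proof}

\subsection{Main result}

Smoothing theory associates with $M$ a fibration $E\to M$, with fibre $\mathrm{Top}/\mathrm{O}$. A smooth structure on an open subset of $M$ determines a section over that subset, up to vertical homotopy (Appendix~\ref{app:smoothing}).

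\begin{de}[$j$-smoothable]
\label{def:jsmooth}
The manifold $M$ is \emph{$j$-smoothable} if every map to $M$ from a finite complex of dimension at most $j$ lifts to $E$. Equivalently, the stable tangent microbundle of $M$ pulls back to a vector bundle on every such complex.
\end{de}

Lemmas \ref{lem:near} and \ref{lem:general} now give the triangulation criteria.

\begin{thm}[triangulation]
\label{thm:criteria}
A closed topological manifold $M$ of dimension $m\ge4$ admits a PL triangulation if the following criteria are met.
\begin{enumerate}
\item \textbf{\textup{Lipschitz atlas}}\, There is a normalized Lipschitz atlas for $M$ \textup{(Notation~\ref{not:atlas})}.
\item \textbf{\textup{flatness}}\, This atlas is flat in codimension $k$, where $3\le k\le m-1$.
\end{enumerate}
More precisely, $M$ is then $(k+1)$-smoothable, and if $k=m-1$ it is smoothable.
\end{thm}

\begin{proof}
By flatness there are sequences $\eta_\nu,r_\nu\to0$ with $\cont^{m-k}(S(\eta_\nu,r_\nu))\to0$. Let $\Gamma_0\subset M$ be a Lipschitz image of a finite $k$-complex. For large $\nu$, Lemma~\ref{lem:general} gives homeomorphisms $T_\nu$ such that $T_\nu(\Gamma_0)$ misses $S(\eta_\nu,r_\nu)$, and $T_\nu(U_i(1))\subset U_i(2)$ for all $i$. Lemma~\ref{lem:near} applies to the sets $T_\nu(\Gamma_0)$. Fixing a large $\nu$, we obtain a homeomorphism $T$, charts $\psi_i$, and a smooth structure on a neighbourhood $W$ of $\Gamma=T(\Gamma_0)$.

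Suppose first that $k=m-1$, and take $\Gamma_0=\bigcup_i\partial U_i(1)$. Each component $Q$ of $M\setminus\Gamma$ meets some $T(U_i(1))$ and misses its boundary. So $Q\subset U_i(2)$ for an index $i=i(Q)$. Add the charts $\psi_{i(Q)}|_Q$ to the smooth atlas of $W$. Distinct components are disjoint, and $Q\cap W\subset W\cap U_{i(Q)}(2)$, so all transition maps are smooth. Thus $M$ is smoothable. It is therefore PL \cite{Wh40}, and $j$-smoothable for every $j$.

Now suppose $k<m-1$, so that $m\ge5$. Let $g\colon K\to M$ be a map from a finite complex of dimension at most $k+1$. The existence of a lift depends only on the homotopy class of $g$. Approximating in one chart after another, we may assume that $g$ is Lipschitz. After subdivision, each simplex $\sigma$ of $K$ is mapped into some $U_{i(\sigma)}(1)$. Take $\Gamma_0=g(K^{(k)})$, where $K^{(k)}$ is the $k$-skeleton, and put $g'=T\circ g$.

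The smooth structure on $W$ gives a section of $E$ over $W$, and hence a lift of $g'$ on $K^{(k)}$. Let $\sigma$ be a $(k+1)$-simplex and let $i=i(\sigma)$. The chart $\psi_i$ defines a smooth structure on $U_i(2)$, which contains $g'(\sigma)$. This structure agrees with that of $W$ on $W\cap U_i(2)$, which contains $g'(\partial\sigma)$. So our lift on $\partial\sigma$ is vertically homotopic to one that extends over $\sigma$, and therefore it extends as well. Hence $g'$ lifts, and so does $g$. Thus $M$ is $(k+1)$-smoothable. Since $k+1\ge4$, it is PL by Lemma~\ref{lem:pl}.
\end{proof}

\section{Atlases of optimal regularity}
\label{sec:construct}

We turn to the converse. In this section $m\ge5$ and $2\le k\le m-1$, and $M$ is $(k+1)$-smoothable. For $k=2$ this is no restriction (Lemma~\ref{lem:pl}). By Sullivan's theorem, $M$ has a Lipschitz atlas, which we normalize as in Notation~\ref{not:atlas}.

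We first remove a set $Z$ of codimension $k+1$, outside which the charts can be made smoothly related. We then adjust the charts so that the transition maps obey uniform bounds at the scale of the distance to $Z$.

\subsection{The singular set}

Since $M$ need not be triangulable, it has no skeleton for us to remove. We use instead the skeleton of a grid in the ambient space.

\begin{lem}[singular set]
\label{lem:singular}
There are a closed set $Z\subset M$ and a smooth structure $\Sigma$ on $M\setminus Z$ such that, for each $i$,
\begin{enumerate}
\item $\vol\{y\in B(4):d(\phi_i^{-1}(y),Z)<t\}\le Ct^{k+1}$ for all $t>0$;
\item on $U_i(3)\setminus Z$, the structure $\Sigma$ is concordant to the one defined by $\phi_i$.
\end{enumerate}
\end{lem}

\begin{proof}
A compact manifold is a Euclidean neighbourhood retract. Let $\pr\colon X\to M$ be a retraction, where $X\subset\R^N$ is a compact polyhedral neighbourhood of $M$. Choose $\ell>0$ so that the $3\ell\sqrt N$-neighbourhood in $\R^N$ of each $U_i(3)$ lies in $X$ and is mapped into $U_i$ by $\pr$. For $a\in\R^N$, define
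\[
Z=\{x\in M:\ x_l-a_l\in\ell\Z\text{ for at least }k+1\text{ indices }l\}.
\]

Let $\mu$ be the finite measure on $M$ obtained by summing the Lebesgue measures of the charts $\phi_i|_{U_i}$. For each set $I$ of $k+1$ indices, push $\mu$ forward to a measure $\mu_I$ on the torus $(\R/\ell\Z)^I$. The Hardy--Littlewood maximal function of $\mu_I$ is finite almost everywhere. So we can choose $a$ such that, for every $I$, the ball of radius $t$ about the image of $a$ has $\mu_I$-measure at most $Ct^{k+1}$. A point within distance $t$ of $Z$ projects into one of these balls, which proves (1).

For $x\in M\setminus Z$, let $u_l\in[0,\ell/2]$ be the distance from $x_l$ to $a_l+\ell\Z$, and let $\lambda>0$ be the $(k+1)$-st smallest of these numbers. Move each $x_l$ away from the nearest point of $a_l+\ell\Z$, until its distance is $\frac\ell2\min\{1,u_l/\lambda\}$. This defines a continuous map $q$ with $|q(x)-x|\le\ell\sqrt N$. At least $N-k$ coordinates of $q(x)$ are at distance $\ell/2$, so $q$ takes values in the $k$-skeleton of the dual grid. Let $Y$ and $Y_i$ be the finite complexes formed by the cells of this skeleton that meet $q(M\setminus Z)$ and $q(U_i(3)\setminus Z)$, respectively. Then $Y\subset X$ and $\pr(Y_i)\subset U_i$.

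Consider the Moore--Postnikov factorization $E\to E_k\to M$. The fibre of the first map is $k$-connected. The fibre of the second is connected, and has no homotopy in degrees above $k$. By hypothesis, $\pr$ lifts to $E$ on the $(k+1)$-skeleton of $X$. The induced lift to $E_k$ extends over all of $X$, and it restricts to a section $s$ of $E_k$ over $M$. Since $\dim Y\le k$, the map $s\circ\pr|_Y$ lifts to a map $\sigma\colon Y\to E$.

Let $e_i$ be a section of $E$ over $U_i$ that represents the structure defined by $\phi_i$. As $U_i$ is contractible, any two sections of $E_k$ over it are vertically homotopic. So we may assume that $e_i$ lifts $s$. On $Y_i$, the maps $\sigma$ and $e_i\circ\pr$ are then two lifts of $s\circ\pr$. They are vertically homotopic, because $\dim Y_i\le k$ and the fibre of $E\to E_k$ is $k$-connected.

Now lift the homotopy $(x,t)\mapsto\pr((1-t)q(x)+tx)$ to $E$, starting from $\sigma\circ q$. At $t=1$ we obtain a section $e$ over $M\setminus Z$. On $U_i(3)\setminus Z$ the homotopy stays in $U_i$, so composing it with $e_i$ gives a second lift. The two lifts begin at vertically homotopic maps, so they end at vertically homotopic sections. Thus $e\simeq e_i$ over $U_i(3)\setminus Z$. By the classification theorem (S2) of Appendix~\ref{app:smoothing}, the section $e$ is represented by a smooth structure $\Sigma$ that satisfies (2).
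\end{proof}

\subsection{Bounding derivatives}

We next show that a smooth embedding which is uniformly close to a bi-Lipschitz map can be reparameterized so as to have controlled derivatives. The \emph{size} of a smooth embedding $g$ at a point is the value there of
\[
\|Dg\|+\|(Dg)^{-1}\|+\|D^2g\|.
\]
In the following lemma it is essential that $\eta$ does not depend on $b$.

\begin{lem}[control on one ball]
\label{lem:ball}
Given $m\ge5$, $\Lambda\ge1$ and $\rho,\eps\in(0,1)$, there is an $\eta>0$ such that for every $b$ there is a $b'$ with the following property. Let $A\subset B(6)$, and let $g\colon B(6)\to\R^m$ be a smooth embedding that is uniformly within $\eta$ of a $\Lambda$-bi-Lipschitz map and has size at most $b$ on $A^\rho\cap B(6)$. Then there is a diffeomorphism $w$ of $\R^m$, with compact support in $B(5)$ and with $|w-\id|\le\eps$, such that $g\circ w$ has size at most $b'$ on $A\cup B(2)$.
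\end{lem}

\begin{proof}
Enlarge $A$ to a union of closed cubes from a fixed fine grid, and halve $\rho$. Only finitely many sets arise in this way. So it suffices to treat a single compact polyhedron $A$, and to obtain the bound on $(A\cap B(6))\cup B(2)$. Choose $\eta$ so that $8\Lambda\eta\le\eps/4$, and so that Lemma~\ref{lem:local}, with parameters $\eps/4$ and $\rho/2$, applies to embeddings within $8\Lambda\eta$ of the identity.

Suppose that the conclusion fails for some $b$. Then there are embeddings $g_\nu$ that satisfy the hypotheses, but for which no admissible $w$ achieves a bound $b'_\nu$, where $b'_\nu\to\infty$. After translating and passing to a subsequence, we may assume that $|g_\nu-f_0|\le2\eta$ for a single $\Lambda$-bi-Lipschitz map $f_0$. We may also assume that the $g_\nu$ converge in $C^1$ on compact subsets of $A^\rho\cap B(6)$.

\emph{Comparing two terms.} The map $g_\nu^{-1}\circ g_\mu$ is defined on $B(5)$, and is within $4\Lambda\eta$ of the identity. To see this, fix $y\in B(5)$. On the sphere $|z-y|=\frac12$ we have $|f_0(z)-f_0(y)|\ge1/(2\Lambda)>4\eta$. So $z\mapsto g_\nu(z)-g_\mu(y)$ has degree $\pm1$ there, and it vanishes at some $z$ inside the sphere. Moreover, $|z-y|\le\Lambda|f_0(z)-f_0(y)|\le4\Lambda\eta$.

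Let $\chi\colon\R^m\to[0,1]$ be a smooth function with compact support in $A^\rho\cap B(5)$ that equals $1$ on $A^{\rho/2}\cap B(4)$. By the inverse function theorem and the bound $b$, as $\mu,\nu\to\infty$ the maps $g_\nu^{-1}\circ g_\mu$ tend to the identity in $C^1$ on the support of $\chi$, and their second derivatives are bounded there. Fix a sufficiently late term $g_*$ of the sequence, and discard the earlier terms. Then the maps
\[
v_\nu=\id+\chi\cdot(g_\nu^{-1}\circ g_*-\id)
\]
satisfy $\|Dv_\nu-I\|\le\frac12$. They are thus diffeomorphisms of $\R^m$. They have uniformly bounded size, and they preserve $A^\rho\cap B(6)$. So the embeddings $g'_\nu=g_\nu\circ v_\nu$ have uniformly bounded size on $A^\rho\cap B(6)$.

Define $h_\nu=(g'_\nu)^{-1}\circ g_*$ on $B(4)$. This smooth embedding is within $8\Lambda\eta$ of the identity, and it equals the identity on $A^{\rho/2}\cap B(4)$. Lemma~\ref{lem:local} gives a homeomorphism $H_\nu$ of $\R^m$, within $\eps/4$ of the identity, that agrees with $h_\nu$ on $B(3)$. It is the identity on $A^{\rho/4}$ and outside a compact subset of $B(4)$.

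\emph{Finitely many classes.} Choose convex polytopes $P_1$ and $P_2$ with
\[
B(5/2)\subset P_1\subset B(3),\qquad B(4)\subset P_2\subset B(5),
\]
and let $P=A\cup P_1\cup\overline{\R^m\setminus P_2}$. Let $\Sigma_\nu$ be the pull-back by $H_\nu$ of the standard smooth structure. Near $P$ the map $H_\nu$ is a local diffeomorphism, so $\Sigma_\nu$ is standard near $P$. By Lemma~\ref{lem:finite}, such structures fall into finitely many concordance classes relative to $P$. Hence there is a $\mu$ such that $\Sigma_\nu$ is in the class of $\Sigma_\mu$ for infinitely many $\nu$.

For these $\nu$, statement (S3) of Appendix~\ref{app:smoothing} gives a diffeomorphism $u_\nu\colon(\R^m,\Sigma_\mu)\to(\R^m,\Sigma_\nu)$ that is the identity near $P$ and satisfies $|u_\nu-\id|\le\eps/4$. Then
\[
w'_\nu=H_\nu\circ u_\nu\circ H_\mu^{-1}
\]
is a diffeomorphism for the standard structure. It is the identity near $A$ and outside $P_2$. For $y\in B(2)$, the point $z=H_\mu^{-1}(y)$ lies in $P_1$, and so
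\[
g'_\nu(w'_\nu(y))=g'_\nu(h_\nu(z))=g_*(z)=g'_\mu(h_\mu(z))=g'_\mu(y).
\]

Put $w_\nu=v_\nu\circ w'_\nu$. It has compact support in $B(5)$, and $|w_\nu-\id|\le\eps$. The map $g_\nu\circ w_\nu$ equals the fixed embedding $g'_\mu$ on $B(2)$, and it equals $g'_\nu$ near $A\cap B(6)$. Its size on these sets is therefore bounded independently of $\nu$. This contradicts the choice of the $g_\nu$.
\end{proof}

We now apply Lemma~\ref{lem:ball} at all scales at once.

\begin{de}[tame map]
Let $O\subset\R^m$ be open, let $\delta\colon O\to[0,\infty)$ be $1$-Lipschitz, and put $\Omega=\{\delta>0\}$. Suppose $f\colon O\to\R^m$ is a topological embedding that restricts to a smooth embedding of $\Omega$. We say that $f$ is \emph{tame} on $A\subset O$ if
\[
\sup_{A\cap\Omega}\bigl(\|Df\|+\|(Df)^{-1}\|+\delta\,\|D^2f\|\bigr)<\infty.
\]
\end{de}

\begin{lem}[control at all scales]
\label{lem:scales}
Given $m\ge5$, $\Lambda\ge1$ and $\eps>0$, there is an $\eta>0$ with the following property. Let $O$, $\delta$, $\Omega$ and $f$ be as above, with $\delta\le\delta_1$. Suppose that $|f-f_0|\le\eta\delta$ for some $\Lambda$-bi-Lipschitz map $f_0\colon O\to\R^m$. Let $A$ and $Q$ be sets with $A^{\delta_1}\cup Q^{\delta_1}\subset O$, and suppose that $f$ is tame on $A^{\delta_1}$. Then there is a homeomorphism $w$ of $O$ such that
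\begin{enumerate}
\item $w$ restricts to a diffeomorphism of $\Omega$, and is the identity outside $Q^{\delta_1}$;
\item $|w-\id|\le\eps\delta$;
\item $f\circ w$ is tame on $A\cup Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s(x)=\delta(x)/100$. Choose a maximal family of points $x_a\in Q\cap\Omega$ for which the balls $B(x_a,s(x_a)/4)$ are disjoint. Write $s_a=s(x_a)$ and $B_a(t)=B(x_a,ts_a)$. Since $s$ is $\frac1{100}$-Lipschitz, the balls $B_a(1)$ cover $Q\cap\Omega$. The balls $B_a(6)$ lie in $Q^{\delta_1}\cap\Omega$, and form a locally finite family in $\Omega$. The radii of any two of them that meet differ by a factor of at most $2$, so each meets a number of others that is bounded in terms of $m$. We can therefore colour them with $n_0=n_0(m)$ colours so that balls of the same colour are disjoint.

For $0\le t\le n_0$ let $\theta_t=2-t/n_0$. Let $A_t$ be the union of the balls $B(x,\theta_ts(x))$, where $x$ ranges over $A\cap\Omega$ and over the $x_a$ of colour at most $t$. Then $A_0\subset A^{\delta_1}$ and $A_{n_0}\supset(A\cup Q)\cap\Omega$. We construct homeomorphisms $w_t$ that satisfy (1), with $|w_t-\id|\le\eps_t\delta$, and with $f\circ w_t$ tame on $A_t$. We start with $w_0=\id$ and $\eps_0=0$.

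Suppose $w_{t-1}$ is given, with $\eps_{t-1}\le1$. For each $x_a$ of colour $t$, consider
\[
g_a(y)=s_a^{-1}\,(f\circ w_{t-1})(x_a+s_ay),\qquad y\in B(6).
\]
We have $|f\circ w_{t-1}-f_0|\le(2\eta+\Lambda\eps_{t-1})\delta$, and $\delta\le106s_a$ on $B_a(6)$. So $g_a$ is within $106(2\eta+\Lambda\eps_{t-1})$ of a $\Lambda$-bi-Lipschitz map.

Let $A'$ be the union of the balls $B(x,\theta_ts(x))$, where $x$ ranges over $A\cap\Omega$ and over the centres of colour less than $t$. Any of these balls that meets $B_a(6)$ has $s(x)\ge s_a/2$. Hence, with $\rho=1/(2n_0)$, the $\rho s_a$-neighbourhood of $A'\cap B_a(6)$ lies in $A_{t-1}$. After rescaling, $g_a$ has size at most $b$ on the part of this neighbourhood that lies in $B(6)$, where $b$ does not depend on $a$.

Given $\eps'\in(0,1)$, Lemma~\ref{lem:ball} now applies, provided that $\eta$ and $\eps_{t-1}$ are small enough in terms of $m$, $\Lambda$ and $\eps'$. Scale the resulting diffeomorphisms back to the disjoint balls $B_a(6)$, and let $v$ be their product. It is a diffeomorphism of $\Omega$ with $|v-\id|\le\eps'\delta$, so it extends by the identity to a homeomorphism of $O$. Put $w_t=w_{t-1}\circ v$, for which we may take $\eps_t=2\eps_{t-1}+\eps'$.

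On $B_a(6)$, the set $A_t$ is contained in $A'\cup B_a(2)$. There the bound $b'$, which is independent of $a$, shows that $f\circ w_t$ is tame. Near any other point of $A_t$ nothing has changed, and such a point lies in $A_{t-1}$. This completes the step.

None of the smallness conditions involves the bounds $b$. So we can choose the parameters in reverse order, starting from $\eps_{n_0}\le\eps$ and ending with $\eta$. Then $w=w_{n_0}$ is as required.
\end{proof}

\subsection{Main result}

It remains to apply Lemma~\ref{lem:scales} to one pair of charts at a time.

\begin{thm}[optimal atlases]
\label{thm:construct}
Let $M$ be a closed topological manifold of dimension $m\ge5$ that is $(k+1)$-smoothable, where $2\le k\le m-1$. Then $M$ has a Lipschitz atlas whose transition maps $f$ are smooth outside a closed set of measure zero, lie in $W^{2,1}_{\mathrm{loc}}$, and satisfy
\[
\vol\{|D^2f|>\lambda\}=O(\lambda^{-k-1}).
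\]
In particular, this is a $W^{2,p}$ atlas for every $p<k+1$. When $k=2$, the hypothesis holds for all $M$.
\end{thm}

\begin{proof}
Let $Z$ and $\Sigma$ be given by Lemma~\ref{lem:singular}. Let $n_1$ be the number of pairs $(i,j)$ with $j<i$, and put $\tau=1/n_1$. Choose a positive $\delta_0\le1/(4L)$ such that the closed $3\delta_0$-neighbourhood of $U_l(t)$ lies in $U_l(t+\tau/2)$, for all $l$ and all $t\in[1,2]$. Define
\[
\delta(x)=\min\{d(x,Z),\delta_0\},\qquad \delta_j(y)=\delta(\phi_j^{-1}(y))/L.
\]
The function $\delta_j$ is $1$-Lipschitz on $B(3)$, and is at most $\delta_0/L$.

\emph{Charts that are smooth off $Z$.} For $\eta\le1/16$, an \emph{$\eta$-chart} is a map $\psi_i=\phi_i\circ h_i$ such that $h_i$ is a homeomorphism of $U_i(3)$ with $d(h_i(x),x)\le\eta\delta(x)$, and $\psi_i$ is a smooth chart for $\Sigma$ on $U_i(3)\setminus Z$. There are $\eta$-charts for every $i$ and every such $\eta>0$. Indeed, Lemma~\ref{lem:singular}(2) and (S3) provide $h_i$ on $U_i(3)\setminus Z$, and it extends by the identity on $Z$.

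For $\eta$-charts, $\delta_j(\psi_j(x))$ is within a factor $2$ of $\delta(x)/L$. Let $O=\psi_j(U_i(5/2)\cap U_j(5/2))$, and consider on $O$ the maps $f=\psi_i\circ\psi_j^{-1}$ and $f_0=\phi_i\circ\phi_j^{-1}$. The map $f_0$ is $L^2$-bi-Lipschitz, and at $y=\psi_j(x)$ we have
\begin{equation}\label{eq:close}
|f(y)-f_0(y)|=|\phi_i(h_i(x))-\phi_i(h_j(x))|\le4L^2\eta\,\delta_j(y).
\end{equation}
Write $\psi_i\sim\psi_j$ on $X\subset M$ if $f$ is tame on $\psi_j(X)$ with respect to $\delta_j$. By the chain rule, this relation is symmetric and transitive on any given set. We also note that if $X\subset U_j(2)$, then the $(\delta_0/L)$-neighbourhood of $\psi_j(X)$ lies in $\psi_j(X^{3\delta_0})$.

\emph{Taming the transition maps.} We treat the pairs $(i,j)$, $j<i$, in lexicographic order. We maintain the property that $\psi_a\sim\psi_b$ on $U_a(t)\cap U_b(t)$ for every pair $(a,b)$ already treated. Here $t$ starts at $2$ and decreases by $\tau$ at each step.

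Let $(i,j)$ be the next pair. Put $t'=t-\tau$ and $t''=t-\tau/2$, and define
\[
Q=U_i(t')\cap U_j(t'),\qquad A=U_i(t')\cap U_j(t'')\cap\bigcup_{l<j}U_l(t').
\]
For $l<j$, the pairs $(i,l)$ and $(j,l)$ have already been treated. So $\psi_i\sim\psi_j$ on $A^{3\delta_0}$, by transitivity. Let $\eps\le1/16$ be given, and suppose that the current charts are $\eta$-charts with $\eta$ small enough in terms of $m$, $L$ and $\eps$. By \eqref{eq:close}, Lemma~\ref{lem:scales} applies to $f$, with the function $\delta_j$ and the sets $\psi_j(A)$ and $\psi_j(Q)$. It yields a homeomorphism $w$. The map $h=\psi_j^{-1}\circ w\circ\psi_j$ has compact support in $U_i(t'')\cap U_j(t'')$, and it is a diffeomorphism of $\Sigma$ off $Z$. We replace $\psi_i$ by $\psi_i\circ h$.

The new transition map is $f\circ w$, so now $\psi_i\sim\psi_j$ on $A\cup Q$. We check that the relation $\psi_i\sim\psi_l$, for $l<j$, survives on $U_i(t')\cap U_l(t')$. The part of this set that lies in $U_j(t'')$ is contained in $A$, and there $\psi_i\sim\psi_j\sim\psi_l$. Near its other points $\psi_i$ has not changed. The remaining treated pairs do not involve $i$.

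To bound the displacement, observe that
\[
d(h(x),x)\le\eta\delta(h(x))+2\eps\delta(x)+\eta\delta(x).
\]
Since $\delta$ is $1$-Lipschitz, this gives $d(h(x),x)\le3(\eta+\eps)\delta(x)$. So the new $\psi_i$ is a $5(\eta+\eps)$-chart. There are only $n_1$ steps, so we can choose the parameters in reverse order, keeping all the charts $\frac1{16}$-charts. At the end, $\psi_i\sim\psi_j$ on $U_i(1)\cap U_j(1)$ for all $i$ and $j$.

\emph{Regularity.} Our atlas consists of the charts $\psi_i|_{U_i(1)}$. Let $f$ be a transition map, and let $y$ and $y'$ lie in a ball contained in its domain. If $|y-y'|<\delta_j(y)/2$, then $\delta_j>0$ on the segment $[y,y']$, and tameness gives $|f(y)-f(y')|\le C|y-y'|$. Otherwise $\delta_j(y)+\delta_j(y')\le5|y-y'|$, and the same bound follows from \eqref{eq:close}. The inverse of $f$ is also a transition map, so $f$ is locally bi-Lipschitz.

Where $\delta_j>0$, the map $f$ is smooth and $|D^2f|\le C/\delta_j$. By Lemma~\ref{lem:singular}(1), $\vol\{\delta_j<t\}\le Ct^{k+1}$. This gives the stated bound for the classical second derivative, which is therefore integrable. To see that it is also the weak derivative of the bounded function $Df$, multiply a test function by $\zeta_t=\min\{1,\max\{0,\delta_j/t-1\}\}$ and integrate by parts. The error term is bounded by a multiple of $\int|\nabla\zeta_t|\le Ct^k$, and so it vanishes as $t\to0$.
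\end{proof}

\section{Sobolev atlases and submanifolds of Euclidean space}
\label{sec:apps}

\subsection{Which manifolds have Sobolev atlases}

Theorems \ref{thm:criteria} and \ref{thm:construct} meet exactly.

\begin{thm}[existence of Sobolev atlases]
\label{thm:class}
Let $M$ be a closed topological manifold of dimension $m\ge5$, and let $1\le p<\infty$. Then $M$ has a $W^{2,p}$ atlas if and only if it is $(\lfloor p\rfloor+1)$-smoothable. In particular:
\begin{enumerate}
\item if $p<3$, then $M$ always has a $W^{2,p}$ atlas;
\item if $3\le p<7$, then $M$ has a $W^{2,p}$ atlas if and only if it is PL;
\item if $p\ge m-1$, then $M$ has a $W^{2,p}$ atlas if and only if it is smoothable.
\end{enumerate}
Statement \textup{(3)} also holds when $m=4$.
\end{thm}

\begin{proof}
Statement (3), for all $m\ge4$, follows from Lemma~\ref{lem:sobolev} and Theorem~\ref{thm:criteria} with $k=m-1$. Now let $m\ge5$. For $p<3$, both sides of the main assertion always hold, by Lemma~\ref{lem:pl} and Theorem~\ref{thm:construct} with $k=2$. For $3\le p<m-1$, apply Lemma~\ref{lem:sobolev} and Theorems \ref{thm:criteria} and \ref{thm:construct} with $k=\lfloor p\rfloor$.

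Suppose $p\ge m-1$. If $M$ is $(\lfloor p\rfloor+1)$-smoothable, then Theorem~\ref{thm:construct} with $k=m-1$ gives a $W^{2,m-1}$ atlas, and so $M$ is smoothable by (3). The converse also follows from (3). Finally, statement (2) follows from the main assertion and Lemma~\ref{lem:pl}.
\end{proof}

\begin{remark}[sharpness]
The manifolds of \cite{Man} are not homeomorphic to any simplicial complex. Nevertheless, by Theorem~\ref{thm:construct}, they have Lipschitz atlases with $\vol\{|D^2f|>\lambda\}=O(\lambda^{-3})$. By Lemma~\ref{lem:sobolev} and Theorem~\ref{thm:criteria}, the bound $o(\lambda^{-3})$ is impossible for them.

The other two exponents are sharp as well. There are PL $8$-manifolds that are not smoothable \cite{EeK}. They have $W^{2,p}$ atlases precisely for $p<7$, and here $7=m-1$.
\end{remark}

\begin{remark}[Riemannian metrics]
Normalize the atlas given by Theorem~\ref{thm:construct} with $k=2$, and let $g_0$ be the Euclidean metric. In the charts of this atlas, the metric $\sum_i(\chi_0\circ\phi_i)\,\phi_i^*g_0$ is locally uniformly positive, and its coefficients are locally in $L^\infty\cap W^{1,p}$ for every $p<3$. So every closed manifold of dimension $m\ge5$, triangulable or not, carries a Riemannian metric with square-integrable Christoffel symbols. This is the regularity class of Geroch and Traschen \cite{GT}.
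\end{remark}

\subsection{Triangulation criteria for submanifolds}

A compact set $M\subset\R^N$ is a \emph{Lipschitz submanifold with curvature in $L^p$} if near each of its points it is, after a rigid motion, the graph of a Lipschitz function $u\in W^{2,p}$ on an open subset of $\R^m$. The norm of the second fundamental form is then comparable to $|D^2u|$. The case $p=\infty$ is that of submanifolds of positive reach, which includes those treated in \cite{BDGW}.

\begin{thm}[triangulation for submanifolds]
\label{thm:subman}
Every compact Lipschitz submanifold with curvature in $L^3$ admits a PL triangulation. Conversely, every closed topological manifold of dimension $m\ge5$ embeds in some $\R^N$ as a Lipschitz submanifold with curvature in $L^p$ for all $p<3$.
\end{thm}

\begin{proof}
For the first assertion we may assume that $m\ge4$ and that $M$ is connected. The projections to the domains of the local graphs form an atlas. Each transition map is the composition of $y\mapsto(y,u(y))$ with an affine map. So this is a $W^{2,3}$ atlas, and Lemma~\ref{lem:sobolev} and Theorem~\ref{thm:criteria} apply.

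For the second assertion, normalize the atlas given by Theorem~\ref{thm:construct} with $k=2$, and use the embedding \eqref{eq:embed}. The image of $U_j(1)$ is a graph over the coordinates $\phi_j$. Each of the other coordinates is a smooth function, with compact support in $B(5)$, composed with a transition map $f$. It is therefore Lipschitz, and its second derivative is bounded by $C(1+|D^2f|)$.
\end{proof}

\subsection{The criteria of Boissonnat, Dyer, Ghosh and Wintraecken}

The triangulation theorem of \cite[Theorem~17]{BDGW} concerns a map $H$ from a manifold complex $\mathcal A$ to $M$. For each vertex $v$ it asks for a chart $\phi_v$, on a connected neighbourhood of the image of the star of $v$, with three properties. The piecewise linear interpolant $\widehat\Phi_v$ of $\phi_v\circ H$ embeds the star. The map $F_v=\phi_v\circ H\circ\widehat\Phi_v^{-1}$ preserves orientation on each simplex, and distorts distances there by less than a positive threshold that depends on the quality of the simplices. Lastly, no other vertex is mapped into the embedded star. It is observed in \cite{BDGW} that these criteria make $\mathcal A$ piecewise linear. The converse rests on a classical subdivision argument.

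\begin{prop}[scope of the criteria]
\label{prop:bdgw}
A closed manifold $M$ of dimension $m\ge4$ admits a pair $(\mathcal A,H)$ that meets these criteria if and only if it is PL, and hence if and only if it has a $W^{2,3}$ atlas. In particular, the criteria do not imply that $M$ has a differentiable structure.
\end{prop}

\begin{proof}
Suppose $M$ is PL. Cover it by the interiors of finitely many PL balls, each with a PL embedding in $\R^m$. Take a triangulation $\mathcal A$ in which these balls are subcomplexes and the embeddings are affine on simplices. Subdivide it so that every closed star lies in the interior of one of the balls. Let $H$ be the identity, and let $\phi_v$ be the corresponding embedding. Then $\widehat\Phi_v=\phi_v$ on the star, so $F_v$ is the identity. The condition on vertices holds because $\phi_v$ is injective.

The statement about $W^{2,3}$ atlases is Theorem~\ref{thm:class}, together with the fact that PL $4$-manifolds are smoothable. Kervaire's $10$-manifold \cite{Ke} is PL and has no differentiable structure.
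\end{proof}

\appendix

\section{Smoothing theory}
\label{app:smoothing}

We collect here the classical results on which the paper relies. For a topological manifold $V$ without boundary, let $E\to V$ be the pull-back of the fibration $B\mathrm O\to B\mathrm{Top}$ by the classifying map of the stable tangent microbundle. Its fibre is $\mathrm{Top}/\mathrm O$. Two smooth structures on $V$ are \emph{concordant} if they are the ends of a smooth structure on $V\times[0,1]$. They are concordant \emph{relative to} a closed set $P$ if this structure is a product near $P\times[0,1]$.

\begin{itemize}
\item[(S1)] \textbf{homotopy groups}\, The space $\mathrm{Top}/\mathrm O$ is $2$-connected, and its homotopy groups are finite. The space $\mathrm{Top}/\mathrm{PL}$ is a $K(\Z/2,3)$, and $\mathrm{PL}/\mathrm O$ is $6$-connected \cite[Essay~V, \S5]{KS}, \cite{KM}.

\item[(S2)] \textbf{classification}\, A smooth structure on an open subset of $V$ determines a vertical homotopy class of sections of $E$ over that subset, compatibly with restriction. If $\dim V\ge5$, this is a bijection from concordance classes to vertical homotopy classes. The same is true relative to a closed set near which a structure is prescribed. It is also true for PL structures, with $B\mathrm{PL}$ in place of $B\mathrm O$ \cite[Essay~IV, Theorem~4.1]{KS}.

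\item[(S3)] \textbf{concordance implies isotopy}\, Let $\dim V\ge5$, let $\Sigma$ and $\Sigma'$ be concordant relative to a closed set $P$, which may be empty, and let $\eps\colon V\to(0,\infty)$ be continuous. Then there is a diffeomorphism $h\colon(V,\Sigma)\to(V,\Sigma')$ that is the identity near $P$ and satisfies $d(h(x),x)\le\eps(x)$ \cite[Essay~I, Theorem~4.1]{KS}.

\item[(S4)] \textbf{Sullivan's theorem}\, Every topological manifold of dimension other than four has a Lipschitz atlas \cite{Su79}; see also \cite{TV81}.
\end{itemize}

We use two immediate consequences.

\begin{lem}[low-dimensional obstructions]
\label{lem:pl}
Every closed manifold $M$ of dimension $m\ge5$ is $3$-smoothable. For $4\le j\le7$, it is $j$-smoothable if and only if it is PL.
\end{lem}

\begin{proof}
The first statement holds because $\mathrm{Top}/\mathrm O$ is $2$-connected. By (S1) and (S2), the only obstruction to a PL structure is a class in $H^4(M;\Z/2)$. If $M$ is $4$-smoothable, this class pulls back to zero on every finite $4$-complex. It then vanishes on every mod~$2$ homology class, and so it is zero. Conversely, if $M$ is PL, then the classifying map lifts to $B\mathrm{PL}$. On a $7$-complex it lifts further to $B\mathrm O$, because $\mathrm{PL}/\mathrm O$ is $6$-connected.
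\end{proof}

\begin{lem}[finiteness]
\label{lem:finite}
Let $m\ge5$, and let $P\subset\R^m$ be a closed subpolyhedron with bounded complement. The smooth structures on $\R^m$ that are standard near $P$ fall into finitely many concordance classes relative to $P$.
\end{lem}

\begin{proof}
By (S2), these classes correspond to homotopy classes of maps $\R^m\to\mathrm{Top}/\mathrm O$ that are constant near $P$. Since $P$ has arbitrarily small regular neighbourhoods, these are the based homotopy classes of maps from the finite complex $\R^m/P$. They are finite in number by (S1).
\end{proof}

\section{Extending embeddings close to the identity}
\label{app:extend}

We use the following form of the theorem of Edwards and Kirby \cite[Theorem~5.1]{EK}, which is valid in every dimension. Let $U\subset\R^m$ be open, let $K_0\subset U$ be compact, and let $D$ be a closed set with a neighbourhood $V$. Given $\eps>0$, there are a compact set $K\subset U$ and an $\eta>0$ with the following property. If $h\colon U\to\R^m$ is an embedding that is within $\eta$ of the identity and equals the identity on $V\cap U$, then there is an embedding $h_1\colon U\to\R^m$ that is the identity on $K_0\cup(D\cap U)$, agrees with $h$ outside $K$, and is within $\eps$ of the identity.

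\begin{lem}[local extension]
\label{lem:local}
Given $m$ and $\eps,\rho>0$, there is an $\eta>0$ with the following property. Let $A\subset\R^m$, and let $h\colon B(4)\to\R^m$ be an embedding with $|h-\id|\le\eta$ that is the identity on $A^\rho\cap B(4)$. Then there is a homeomorphism $H$ of $\R^m$, with $|H-\id|\le\eps$, that agrees with $h$ on $B(3)$, and is the identity on $A^{\rho/2}$ and outside a compact subset of $B(4)$.
\end{lem}

\begin{proof}
Fix a grid of cubes of diameter $\rho/8$. Let $D$ be the union of the closed cubes that meet $A^{\rho/2}\cap B(4)$, and let $V=D^{\rho/8}\subset A^\rho$. There are only finitely many possibilities for $D$. So the theorem above applies with a single $\eta$, taking $U=B(4)$ and $K_0=\overline{B(3)}$, and with $\eps/2$ in place of $\eps$.

The embeddings $h$ and $h_1$ agree outside $K$, so they have the same image, by the Jordan--Brouwer theorem and invariance of domain. Let $H=h\circ h_1^{-1}$ on this image. It is the identity outside $h(K)$, so it extends by the identity to $\R^m$. If $\eta$ is small, then $h(K)\subset B(4)$ and $|H-\id|\le\eps$. Moreover, $H=h$ wherever $h_1$ is the identity, which gives the remaining properties.
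\end{proof}

\begin{lem}[uniform extension]
\label{lem:uniform}
Given $m$ and $\eps>0$, there is an $\eta>0$ with the following property. If $X\subset\R^m$ is bounded, $s>0$, and $h\colon X^s\to\R^m$ is an embedding with $|h-\id|\le\eta s$, then there is a homeomorphism $H$ of $\R^m$ that agrees with $h$ on $X$ and satisfies $|H-\id|\le\eps s$.
\end{lem}

\begin{proof}
Rescale so that $s=5$, and choose a maximal $1$-separated set $\{x_a\}$ in $X$. Colour it with $n_0=n_0(m)$ colours so that the balls $B(x_a,4)$ of any one colour are disjoint. Starting with $H_0=\id$, we construct homeomorphisms $H_t$ such that $H_t^{-1}\circ h$ is the identity on $B(x_a,2-t/n_0)$ whenever $x_a$ has colour at most $t$.

Given $H_{t-1}$, apply Lemma~\ref{lem:local} to $H_{t-1}^{-1}\circ h$ on each ball $B(x_b,4)$ of colour $t$. Here we take $\rho=1/n_0$, and $A$ is the union of the balls $B(x_a,2-t/n_0)$ of smaller colour. The resulting homeomorphisms have disjoint supports. Let $G$ be their product, and put $H_t=H_{t-1}\circ G$. Then $H_t^{-1}\circ h$ is the identity on $A$ and on each $B(x_b,3)$.

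There are $n_0$ steps, so the smallness parameters can be chosen in reverse order. The balls $B(x_a,1)$ cover $X$, and so $H=H_{n_0}$ is as required.
\end{proof}

\end{document}
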